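\documentclass[11pt]{article}
\usepackage[a4paper, margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm, mathtools, enumerate}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Car}{\mathcal{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\ps}[1]{[\![#1]\!]}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Norm}{Norm}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{ex}[defi]{Example}
\theoremstyle{plain}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
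\newtheorem{prop}[defi]{Proposition}

\title{A Sharp Density Theorem for $p$-Curvatures on Algebraic Groups and an Effective $p$-Curvature Criterion for Abel's Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of Bost, a Lie subalgebra of the Lie algebra of an algebraic group over a number field is algebraic if it is closed under $p$-th powers modulo almost all primes. We prove that any set of rational primes of density greater than $3/4$ suffices, for every group and every number field, and that $3/4$ is optimal. It follows that a linear differential equation with Liouvillian solutions has only algebraic solutions as soon as more than three quarters of its $p$-curvatures vanish. For commutative groups we also bound explicitly the first prime at which a non-algebraic subalgebra fails to be closed under $p$-th powers. We deduce that the algebraicity of the solutions of $y'=uy$, where $u$ is an algebraic function defined by a polynomial of given degree, is decided by the $p$-curvatures at primes bounded polynomially in the height.
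\end{abstract}

\section{Introduction}\label{sec:intro}

Let $K$ be a number field and consider a linear differential system
\begin{equation}\label{eq:lin}
Y'(x)=A(x)Y(x)
\end{equation}
with coefficients in $K(x)$. One of the oldest questions about such a system is whether its solutions are algebraic functions. Grothendieck's \emph{$p$-curvature conjecture} \cite{Kat72} proposes an arithmetic answer. The system can be reduced at almost every finite place $v$ of $K$. If $p$ is the residue characteristic, the operator $(\partial-A)^p$ then becomes a linear map, called the $p$-curvature. The conjecture predicts that all solutions are algebraic if this map is zero for almost all $v$. We refer to \cite{BCR24} for a survey.

For the first-order equation
\begin{equation}\label{eq:abel}
y'(x)=u(x)y(x)
\end{equation}
with $u$ rational, Honda \cite{Hon81} derived the conjecture from Kronecker's theorem on polynomials that split modulo almost all primes. When $u$ is an algebraic function, the question is known as \emph{Abel's problem}, and the conjecture was proved by D.~V. and G.~V. Chudnovsky \cite{ChCh85}. Andr\'e \cite{And04} and Bost \cite{Bos01} extended this to all systems \eqref{eq:lin} with \emph{Liouvillian} solutions, that is, to those whose differential Galois group has a solvable identity component.

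All of these results, including Kronecker's, follow from one statement on algebraic groups. A Lie subalgebra of $\Lie G$ is called \emph{algebraic} if it is the Lie algebra of an algebraic subgroup of $G$. It is \emph{$p$-closed at $v$} if its reduction at $v$ is stable under the $p$-th power map on invariant derivations.

\begin{thm}[Bost {\cite[Thm.~2.3]{Bos01}}]\label{thm:Bost}
Let $G$ be an algebraic group over $K$. A Lie subalgebra of $\Lie G$ that is $p$-closed at almost all places is algebraic.
\end{thm}

Kronecker's theorem needs far less than almost all primes. A set of density greater than $1/2$ is enough, whatever the degree of the polynomial. An explicit finite set is also enough. F\"urnsinn and Pannier \cite{FP25} obtained such a set by the Chudnovskys' method, and used it to make Honda's theorem effective. They expressed the hope that similar results hold for algebraic coefficients. The purpose of this article is to prove both kinds of refinement for Theorem~\ref{thm:Bost} and to apply them to differential equations.

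We measure sets of places as follows. For a place $v$ above the prime $p_v$ put $w_v\coloneqq[K_v:\Q_{p_v}]/[K:\Q]$, and for a set $S$ of finite places put
\[
\mu_S(X)\coloneqq\sum_{v\in S,\ p_v\le X}w_v\,\frac{\log p_v}{p_v}.
\]
This quantity does not change when $K$ is enlarged and $S$ is replaced by the places above it. If $S$ consists of all places above a set of rational primes of natural density $\beta$, then $\mu_S(X)=(\beta+o(1))\log X$. Our main result is the following.

\begin{thm}\label{thm:main}
Let $G$ be an algebraic group over $K$, and let $\h\subset\Lie G$ be a Lie subalgebra that is not algebraic. Let $S$ be the set of places at which $\h$ is not $p$-closed. Then
\begin{equation}\label{eq:quarter}
\mu_S(X)\ge\tfrac14\log X-O(1).
\end{equation}
In particular, a Lie subalgebra that is $p$-closed at all places above a set of rational primes of density greater than $3/4$ is algebraic. The constants $1/4$ and $3/4$ are optimal.
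\end{thm}

Density versions of Theorem~\ref{thm:Bost} go back to work of Gasbarri, Herblot and Tang \cite{Gas10, Her12, Tan18}. The threshold provided by their method tends to $1$ as the dimension of $G$ grows, see Section~\ref{sec:comparison}. A threshold independent of the dimension gives a statement on differential equations that does not involve the order, the singularities or the genus.

\begin{thm}\label{thm:ode}
Consider one of the following equations, defined over $K$:
\begin{enumerate}[(1)]
\itemsep0em
\item a separable equation $y'=u_1(x)u_2(y)$, with non-zero algebraic functions $u_1,u_2$;
\item a linear system \eqref{eq:lin} all of whose solutions are Liouvillian.
\end{enumerate}
If the equation has a transcendental solution, then the set $S$ of places at which its $p$-curvature is non-zero satisfies \eqref{eq:quarter}. In case (1) the constant $1/4$ is optimal.
\end{thm}

The $p$-curvature of a separable equation is recalled in Section~\ref{ssec:ode}. The same method bounds the smallest element of $S$. For commutative groups, Theorem~\ref{thm:explicit} gives a fully explicit bound in terms of equations for $G$ and $\h$. For Abel's problem it leads to the following criterion.

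\begin{thm}\label{thm:abel}
For every $n\ge1$ there is a constant $C=C(n)$ with the following property. Let $P\in\Z[x,t]$ be absolutely irreducible, of total degree at most $n$ and of positive degree in $t$, with coefficients of absolute value at most $H$. Let $u(x)$ satisfy $P(x,u(x))=0$ and put $\sigma\coloneqq(2H)^C$. Then the $p$-curvature $u^{(p-1)}+u^p\in\F_p(x)[t]/(P)$ of \eqref{eq:abel} is defined for all primes $p>\sigma$, and the following are equivalent.
\begin{enumerate}[(1)]
\itemsep0em
\item Equation \eqref{eq:abel} has a non-zero algebraic solution.
\item The $p$-curvature vanishes for all primes $p>\sigma$.
\item The $p$-curvature vanishes for all primes $p$ with $\sigma<p\le\sigma^C$.
\end{enumerate}
\end{thm}

The polynomial dependence on $H$ matches that of \cite{FP25} for rational $u$. The exponent $C(n)$ is read off from the equations of finitely many families of generalized Jacobians. We do not estimate it as a function of $n$.

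The idea behind Theorem~\ref{thm:main} is to use the \emph{rank} of the $p$-curvature. Suppose that $\dim\h=d$ and that the $p$-curvature has rank $\rho$. In suitable coordinates, only $\rho$ of the $d$ directions along $\h$ then produce a significant power of $p$ in the denominators of Taylor expansions. These directions vary with $p$, so an estimate for a single Taylor coefficient cannot profit from this. A determinant formed from \emph{all} coefficients up to a given order does not depend on the coordinates, up to $p$-adic units, and its denominator at $p$ shrinks by the exponent $\rho/d$.

\paragraph{Structure of the Paper.}
Section~\ref{sec:reduction} reduces Theorems~\ref{thm:main} and~\ref{thm:ode} to a lower bound for the average rank of the $p$-curvature, Theorem~\ref{thm:rank}. Section~\ref{sec:comparison} discusses earlier work. In Section~\ref{sec:det} we prove the determinant inequality on which everything rests. From it we deduce Theorem~\ref{thm:rank} and the explicit bound in Section~\ref{sec:primes}, and Theorem~\ref{thm:abel} in Section~\ref{sec:abel}. Section~\ref{sec:examples} contains the examples that prove optimality.

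\section{Reformulations of the Problem}\label{sec:reduction}

\subsection{The Rank of the $p$-Curvature}

Let $G$ be a connected commutative algebraic group of dimension $n$ over $K$, with Lie algebra $\g$, and let $\h\subset\g$ be a subspace of dimension $d$. After inverting finitely many primes, $G$ extends to a smooth commutative group scheme and $\h$ to a direct summand of its Lie algebra. Write $\h_v\subset\g_v$ for the reductions at $v$. The \emph{$p$-curvature} of $\h$ is the map
\[
\psi_v\colon\h_v\to\g_v/\h_v,\qquad \xi\mapsto\xi^p\bmod\h_v .
\]
It is additive and $p$-linear over a perfect field, so it has a rank $\rho_v$ and a kernel of dimension $d-\rho_v$. We have $\rho_v\le\min(d,n-d)$, and $\h$ is $p$-closed at $v$ exactly when $\rho_v=0$.

Following W\"ustholz \cite{Wus89}, we call the pair $(G,\h)$ \emph{semistable} if every connected algebraic subgroup $G'\ne G$ defined over $\Qb$ satisfies
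\begin{equation}\label{eq:semistable}
\dim\bigl(\h/(\h\cap\Lie G')\bigr)\ge\frac dn\,\dim(G/G').
\end{equation}
Then \eqref{eq:semistable} also holds for subgroups defined over $\CC$. Indeed, such a subgroup is defined over a finitely generated $\Qb$-algebra, and a general specialization preserves both sides.

\begin{thm}\label{thm:rank}
If $(G,\h)$ is semistable and $0<d<n$, then
\[
\sum_{p_v\le X}w_v\,\rho_v\,\frac{\log p_v}{p_v}\ \ge\ \frac{d(n-d)}{2n}\log X-O(1).
\]
\end{thm}

The constant is optimal for all $d$ and $n$, see Example~\ref{ex:CM}. We prove Theorem~\ref{thm:rank} in Section~\ref{sec:primes} and assume it for the rest of this section.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may enlarge $K$ and discard finitely many places. Homomorphisms of group schemes commute with $p$-th powers. We may therefore replace $G$ by a subgroup whose Lie algebra contains $\h$. For the same reason, it suffices to prove \eqref{eq:quarter} for the image of $\h$ in some quotient of $G$.

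First replace $G$ by the smallest algebraic subgroup whose Lie algebra contains $\h$, which is connected. We reduce to the commutative case by a classical argument. The Lie algebra of the normalizer of $\h$ contains $\h$, so $G$ normalizes $\h$. The Lie algebra of the kernel of the action of $G$ on $\g/\h$ also contains $\h$, so this action is trivial. Hence $\Lie[G,G]=[\g,\g]\subset\h$, and we may pass to $G/[G,G]$.

Now $G$ is commutative, $\h\ne\g$, and $\h$ has non-zero image in every non-zero quotient of $G$. Among the non-zero quotients by connected subgroups, choose one for which the ratio of the dimension of the image of $\h$ to the dimension of the quotient is minimal. This ratio lies strictly between $0$ and $1$, and the new pair is semistable. Let $d$ and $n$ be its dimensions. Since $\rho_v\le\min(d,n-d)$, Theorem~\ref{thm:rank} gives
\[
\mu_S(X)\ge\frac{\max(d,n-d)}{2n}\log X-O(1)\ge\frac14\log X-O(1).
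\]
Optimality is shown in Example~\ref{ex:lemniscate}.
\end{proof}

\subsection{From Differential Equations to Algebraic Groups}\label{ssec:ode}

The passage to algebraic groups uses generalized Jacobians, as in earlier proofs of the first-order case. We need the following consequence of Rosenlicht's theory \cite[Ch.~V]{Ser88}.

\begin{thm}[Rosenlicht]\label{thm:Ros}
Let $\omega$ be a rational $1$-form on a smooth connected curve $\Gamma$ over an algebraically closed field of characteristic zero. There are a dense open subset $\Gamma^\circ$, a connected commutative algebraic group $J$ of positive dimension, and a morphism $\varphi\colon\Gamma^\circ\to J$, such that $\varphi^*$ is injective on invariant $1$-forms and $\omega=\varphi^*\tilde\omega$ for an invariant form $\tilde\omega$.
\end{thm}

In characteristic $p$ we use the Cartier operator $\Car$ on closed $1$-forms. It commutes with pull-backs, and for every vector field $\xi$ it satisfies
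\begin{equation}\label{eq:Cartier}
\bigl((\Car\lambda)(\xi)\bigr)^p=\lambda(\xi^p)-\xi^{p-1}\bigl(\lambda(\xi)\bigr),
\end{equation}
see \cite[Ch.~2]{Car58}. Invariant forms on a commutative group are closed, and $\Car$ maps them to invariant forms.

\begin{lem}\label{lem:transfer}
Let $k$ be a perfect field. For $i=1,2$ let $\varphi_i\colon\Gamma_i\to J_i$ be a morphism from a smooth geometrically connected curve to a smooth connected commutative group over $k$, such that $\varphi_i^*$ is injective on invariant forms. Let $\tilde\omega_i\neq0$ be an invariant form on $J_i$, and put
\[
\omega_i\coloneqq\varphi_i^*\tilde\omega_i,\qquad\lambda\coloneqq\omega_2-\omega_1,\qquad\tilde\lambda\coloneqq\tilde\omega_2-\tilde\omega_1,\qquad\h\coloneqq\ker\tilde\lambda\subset\Lie(J_1\times J_2).
\]
\begin{enumerate}[(1)]
\itemsep0em
\item If $k\subset\CC$ and $\h$ is algebraic, then all integral curves of $\lambda=0$ on $\Gamma_1\times\Gamma_2$ are algebraic.
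\item If $k$ has characteristic $p$ and some rational vector field $\xi\ne0$ on $\Gamma_1\times\Gamma_2$ satisfies $\lambda(\xi)=\lambda(\xi^p)=0$, then $\h$ is stable under $p$-th powers.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $\h=\Lie G'$. Then $\lambda$ is the pull-back of an invariant form under the morphism from $\Gamma_1\times\Gamma_2$ to the one-dimensional group $(J_1\times J_2)/G'$. This morphism is non-constant because $\lambda\ne0$, and the integral curves lie in its fibres. This proves (1).

In the situation of (2), formula \eqref{eq:Cartier} gives $(\Car\lambda)(\xi)=0$. Thus $\Car\lambda=c\lambda$ for a rational function $c$. Comparing components, we find that $c=\Car\omega_1/\omega_1=\Car\omega_2/\omega_2$ lies in $k(\Gamma_1)\cap k(\Gamma_2)=k$. By the injectivity of the $\varphi_i^*$ we get $\Car\tilde\lambda=c\tilde\lambda$. Applying \eqref{eq:Cartier} to $\tilde\lambda$ and $\eta\in\h$ yields $\tilde\lambda(\eta^p)=0$.
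\end{proof}

To the equation $y'=u_1(x)u_2(y)$ we attach the derivation $\xi=\partial_x+u_1u_2\,\partial_y$ of the field $K(x,u_1,y,u_2)$. Modulo $v$ we have $\xi^p(x)=0$, and the \emph{$p$-curvature} of the equation is $\xi^p(y)$. So the $p$-curvature vanishes exactly when $\xi^p=0$. It equals $(u_1^{(p-1)}+u_1^p)y$ if $u_2=y$, and it equals $u_1^{(p-1)}$ if $u_2=1$.

\begin{proof}[Proof of Theorem~\ref{thm:ode}]
For (1), apply Theorem~\ref{thm:Ros} to $\omega_1=u_1\,dx$ and $\omega_2=dy/u_2$ on the curves defined by $u_1$ and $u_2$. After enlarging $K$, the hypotheses of Lemma~\ref{lem:transfer} hold over $K$ and over almost all residue fields. By the first part of the lemma, $\h$ is not algebraic. By the second part, $\h$ is $p$-closed at almost every place at which the $p$-curvature of the equation vanishes. So Theorem~\ref{thm:main} gives \eqref{eq:quarter}. Optimality is shown in Example~\ref{ex:lemniscate}.

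For (2), the differential Galois group becomes connected and solvable over a finite extension $F$ of $\Qb(x)$. By the Lie--Kolchin theorem, the associated differential module over $F$ has a flag $M_1\subset M_2\subset\cdots$ with quotients of rank one \cite[Ch.~1--2]{vdPS03}. At almost all places, the vanishing of the $p$-curvature passes to any given subquotient. If one of the rank one quotients has a transcendental solution, we conclude by (1) with $u_2=y$.

Otherwise we enlarge $F$ so that all these quotients are trivial. The whole module is still non-trivial; let $M_j$ be the first non-trivial term of the flag. It has a basis with $e_1'=\dots=e_{j-1}'=0$ and $e_j'=\sum_{i<j}a_ie_i$. Some $a_i$ is not a derivative in $F$, since $M_j$ would otherwise be trivial. By taking traces we see that $y'=a_i$ has no algebraic solution. Dividing $M_j$ by the span of the $e_l$ with $l\ne i,j$, we obtain a subquotient whose $p$-curvature vanishes exactly when $a_i^{(p-1)}$ does. We conclude by (1) with $u_2=1$.
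\end{proof}

\section{Other Approaches}\label{sec:comparison}

\subsection{Density Statements}

Gasbarri \cite{Gas10} and Herblot \cite{Her12} proved inequalities of Schneider--Lang type in which the density of the non-vanishing $p$-curvatures appears as a parameter. Building on their work, Tang \cite{Tan18} showed that density one suffices in Theorem~\ref{thm:Bost} for commutative groups, and studied smaller densities for absolute Tate cycles.

Let $d=\dim\h$, and let $n$ be the dimension of the smallest algebraic subgroup whose Lie algebra contains $\h$. These arguments charge a full factorial denominator to each exceptional prime. The lower bound for the exceptional density that comes out of this count is $(n-d)/(2n)$; for $d=1$ and $K=\Q$ see \cite[Thm.~6.1]{Her12}. For $d\le n/2$ this already reaches $1/4$, and in that range our constant is not new. Differential equations, however, lead to hyperplanes, as in Lemma~\ref{lem:transfer}. There the count gives $1/(2n)$, where $n$ grows with the genus and with the number of poles. For a semistable hyperplane, Theorem~\ref{thm:rank} gives $(n-1)/(2n)$.

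\subsection{Effective Statements}

Abel's problem is decidable by work of Risch \cite{Ris70}, which bounds the order of a torsion point on a Jacobian and does not use $p$-curvatures. For rational $u$, the vanishing of the $p$-curvatures is governed by the splitting of a polynomial. This is the setting of \cite{FP25}, and bounds for the least non-split prime apply to it as well. A similar reduction to Kronecker's theorem works for separable equations with rational coefficients \cite{Gra26}. We know of no such description on curves of positive genus. For abelian varieties, Graftieaux \cite{Gra01} turned the Chudnovskys' method into a quantitative isogeny criterion, with hypotheses on formal groups instead of $p$-curvatures.

\subsection{Determinants and Interpolation}

Interpolation determinants were introduced into transcendence theory by Laurent \cite{Lau91}, and they are closely related to the slope inequalities of \cite{Bos01}. Ranks modulo $p$ are used to control the valuation of a determinant in other recent work, for instance in \cite{Mat26} on finite zeta values. Among the auxiliary results below, Lemma~\ref{lem:diff} is the usual device of differentiating through an addition formula, and Lemma~\ref{lem:interp} is an interpolation estimate of the kind proved by Masser and Fischler, see \cite{Fis05}. We include their short proofs.

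\section{A Determinant Inequality}\label{sec:det}

In this section and the next, $G$ is connected and commutative, and $\h\subset\Lie G$ has dimension $d\ge1$. We restrict polynomial functions on $G$ to the formal subgroup tangent to $\h$ and form a non-zero determinant from their Taylor coefficients. Then we bound its denominator and its norm, and compare the two bounds.

\subsection{Charts and Their Growth}

The \emph{length} of a complex polynomial is the sum of the absolute values of its coefficients.

\begin{defi}\label{def:chart}
Let $q,m\ge1$ be integers such that $K$ is unramified outside $q$, and let $L\ge1$. A \emph{chart} for $(G,\h)$ with parameters $(q,m,L)$ consists of:
\begin{enumerate}[(1)]
\itemsep0em
\item a smooth commutative group scheme over $\OO_K[1/q]$ with generic fibre $G$, an affine open neighbourhood $U$ of its unit section $e$, and generators $x_1,\dots,x_r$ of the $\OO_K[1/q]$-algebra $\OO(U)$ that vanish on $e$;
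\item invariant derivations $\xi_1,\dots,\xi_d$ of this group scheme that span $\h$ and are linearly independent modulo every $v\nmid q$;
\item polynomials $P_{ij}\in q^{-1}\OO_K[x]$ with $\xi_j(x_i)=P_{ij}(x)$;
\item polynomials $\Psi_0,\dots,\Psi_r\in K[x,x']$, of degree at most $m$ in $x$ and at most $m$ in $x'$, with $\Psi_0(0,0)=1$ and
\[
x_i(g+g')=\Psi_i(x(g),x(g'))/\Psi_0(x(g),x(g'))\quad\text{near }(e,e)\in G\times G.
\]
\end{enumerate}
We require the $P_{ij}$ and $\Psi_i$ to have length at most $L$ under every embedding $K\to\CC$.
\end{defi}

Every pair $(G,\h)$ has a chart: choose these data over $K$ and take $q$ sufficiently divisible. We fix a chart and put
\[
f_i(z)\coloneqq x_i\bigl(\exp(z_1\xi_1+\dots+z_d\xi_d)\bigr)\in K\ps{z},\qquad z=(z_1,\dots,z_d).
\]
Then $f_i(0)=0$, and $\xi_j$ acts on polynomials in the $f_i$ as $\partial_j=\partial/\partial z_j$.

Let $\Lambda\ge\max(q,2)$ and $\kappa\ge1$. We say that the chart has \emph{growth $(\Lambda,\kappa)$} if the following holds for every embedding $K\to\CC$ and every $R\ge1$. There is a holomorphic function $\theta$ on the open polydisc of radius $R/\Lambda$, with $\theta(0)=1$, such that the $\theta f_i$ extend holomorphically to this polydisc and
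\[
\max(|\theta|,|\theta f_1|,\dots,|\theta f_r|)\le\Lambda^{R^\kappa}.
\]

\begin{lem}\label{lem:growth}
A chart with parameters $(q,m,L)$ has
\begin{enumerate}[(1)]
\itemsep0em
\item growth $(\Lambda,2)$ for some $\Lambda$;
\item growth $(\Lambda,\kappa)$ for $\Lambda=\max(q,2dL)$ and $\kappa=\log_2(2m)$.
\end{enumerate}
\end{lem}

\begin{proof}
By a theorem of Serre \cite{Ser79}, the group $G_\CC$ has a projective embedding in which the exponential map is given by a tuple $\Theta$ of entire functions without common zero, with $\log\|\Theta(z)\|\le c(1+\|z\|^2)$. Write $x_i=A_i/A_0$ with forms $A_i$ of equal degree and $A_0(e)\ne0$. Then $\theta=A_0(\Theta)/A_0(\Theta(0))$, restricted to $\h$, satisfies (1) for large $\Lambda$.

For (2) we iterate the duplication formula, an idea that goes back to Poincar\'e. The map $s\mapsto f(sz)$ solves the system $dx_i/ds=\sum_jz_jP_{ij}(x)$ with initial value $0$. If $\max|z_j|<1/(dL)$, the right-hand sides have modulus less than $1$ on the unit polydisc. So $f$ is holomorphic, with $|f_i|\le1$, on the polydisc of radius $1/(dL)$.

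Let $\Phi=(\Phi_0,\dots,\Phi_r)$ be the homogenization in degree $2m$ of the polynomials $\Psi_i(x,x)$. For the maximum norm we have $\|\Phi(W)\|\le L\|W\|^{2m}$. Near $z=0$, the vector $\Phi(1,f(z))$ is a multiple of $(1,f(2z))$, by a factor that equals $1$ at $0$. Put $k=\lfloor\log_2R\rfloor$. The $k$-th iterate $\Phi^{\circ k}(1,f(2^{-k}z))$ therefore has the form $\theta(z)\cdot(1,f(z))$ near $0$, with $\theta(0)=1$. It is holomorphic on the polydisc of radius $2^k/(dL)\ge R/\Lambda$, and there it is bounded by
\[
L^{1+2m+\dots+(2m)^{k-1}}\le L^{(2m)^k}\le\Lambda^{R^\kappa}.\qedhere
\]
\end{proof}

\subsection{The Determinant and Its Estimates}

We order $\N^d$ first by the total degree $|\alpha|$ and then lexicographically. The \emph{leading exponent} of a non-zero series $F$ is the smallest $\alpha$ for which the coefficient $[z^\alpha]F$ is non-zero. The number of leading exponents in a finite-dimensional space of series equals its dimension.

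For integers $D,T\ge1$, let $\PP_D\subset K\ps z$ be the span of the monomials of degree at most $D$ in $f_1,\dots,f_r$. Let $\Delta=\Delta(D,T)$ be the set of those leading exponents of elements of $\PP_D$ that have total degree at most $T$. We put
\[
N\coloneqq\#\Delta,\qquad\tau\coloneqq\frac1N\sum_{\alpha\in\Delta}|\alpha|,
\]
and we call $\Delta$ \emph{full} if it contains every $\alpha$ with $|\alpha|\le T$.

The image of $\PP_D$ in $K\ps z/(z)^{T+1}$ has dimension $N$. Choose monomials $F_1,\dots,F_N$ of degree at most $D$ in the $f_i$ that map to a basis of this image. Their span has a basis $(E_\alpha)_{\alpha\in\Delta}$ in which $E_\alpha$ has leading exponent $\alpha$. Hence
\[
\delta\coloneqq\det\bigl([z^\alpha]F_j\bigr)_{\alpha\in\Delta,\ 1\le j\le N}\in K
\]
is non-zero. All estimates for $\delta$ use the following remark. For $\alpha\in\Delta$, let $\ell_\alpha$ be a linear form on power series which is the sum of $c_\alpha[z^\alpha]$ and a linear combination of the $[z^\gamma]$ with $|\gamma|<|\alpha|$. Then
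\begin{equation}\label{eq:triangular}
\det\bigl(\ell_\alpha(F_j)\bigr)=\delta\prod_{\alpha\in\Delta}c_\alpha .
\end{equation}
Indeed, in the basis $(E_\alpha)$ both matrices are triangular, and $\ell_\alpha(E_\alpha)=c_\alpha[z^\alpha]E_\alpha$.

\subsubsection{Bounding the Denominator}

We normalize $\ord_v$ by $\ord_v(p_v)=1$. For $v\nmid q$ we put
\[
\varepsilon_v\coloneqq\begin{cases}\rho_v/d&\text{if $\Delta$ is full,}\\ \min(\rho_v,1)&\text{otherwise.}\end{cases}
\]
The third assertion of the next lemma is the key to Theorem~\ref{thm:rank}.

\begin{lem}\label{lem:den}
Let $v$ be a place above $p$.
\begin{enumerate}[(1)]
\itemsep0em
\item If $p\mid q$, then $-\ord_v\delta\le N\tau\bigl(\ord_vq+\frac1{p-1}\bigr)$.
\item If $p\nmid q$ and $p>T$, then $-\ord_v\delta\le0$.
\item If $p\nmid q$, then $-\ord_v\delta\le N\tau\bigl(\frac{\varepsilon_v}p+\frac1{p(p-1)}\bigr)$.
\end{enumerate}
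\end{lem}

\begin{proof}
The operators $q\partial_j$ preserve $\OO_K[f_1,\dots,f_r]$. So the forms $\ell_\alpha(F)=q^{|\alpha|}(\partial^\alpha F)(0)$ take integral values on the $F_j$, and they have $c_\alpha=q^{|\alpha|}\alpha!$. We have $\ord_v\alpha!\le|\alpha|/(p-1)$, and $\ord_v\alpha!=0$ if $p>T$. Now (1) and (2) follow from \eqref{eq:triangular}.

Let $p\nmid q$, let $\OO_v$ be the local ring of $\OO_K$ at $v$, and put $\mathcal A=\OO(U)\otimes\OO_v$. The ring $\mathcal A$ is torsion-free, and $p$ generates the maximal ideal of $\OO_v$. Suppose that $0\le a\le d$ and that the reductions of $\xi_{a+1},\dots,\xi_d$ lie in $\ker\psi_v$. For $j>a$ there is then an $\OO_v$-linear combination $\eta_j$ of $\xi_1,\dots,\xi_d$ such that $\xi_j^p-\eta_j$ acts as zero on $\mathcal A/p\mathcal A$. Thus the operator $Q_j\coloneqq(\xi_j^p-\eta_j)/p$ preserves $\mathcal A$, and so does
\[
\prod_{j\le a}\xi_j^{\alpha_j}\ \prod_{j>a}Q_j^{\lfloor\alpha_j/p\rfloor}\,\xi_j^{\alpha_j-p\lfloor\alpha_j/p\rfloor}.
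\]
Let $\ell_\alpha$ be this operator followed by evaluation at $e$. It takes values in $\OO_v$ on the $F_j$. Its term of highest order is $\xi^\alpha$ divided by $\prod_{j>a}p^{\lfloor\alpha_j/p\rfloor}$. By Legendre's formula,
\[
\ord_vc_\alpha=\ord_v\alpha!-\sum_{j>a}\Bigl\lfloor\frac{\alpha_j}p\Bigr\rfloor\le\frac{\alpha_1+\dots+\alpha_a}p+\frac{|\alpha|}{p(p-1)} .
\]
Therefore \eqref{eq:triangular} gives
\begin{equation}\label{eq:local}
-\ord_v\delta\le\frac1p\sum_{\alpha\in\Delta}(\alpha_1+\dots+\alpha_a)+\frac{N\tau}{p(p-1)} .
\end{equation}
We may always take $a=d$, and we may take $a=0$ if $\rho_v=0$. This proves (3) when $\Delta$ is not full.

Now let $\Delta$ be full. Changing the basis $\xi_1,\dots,\xi_d$ by a matrix in $\mathrm{GL}_d(\OO_v)$ amounts to a linear substitution in $z$. This substitution is an automorphism of the free $\OO_v$-module $\OO_v[z]/(z)^{T+1}$, so it multiplies $\delta$ by a unit of $\OO_v$. We may thus assume that the last $d-\rho_v$ basis vectors reduce to a basis of $\ker\psi_v$, and take $a=\rho_v$. Since $\Delta$ is invariant under permutations of the coordinates, the sum in \eqref{eq:local} equals $N\tau\rho_v/d$.
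\end{proof}

\subsubsection{Bounding the Norm}

\begin{lem}\label{lem:norm}
Suppose that the chart has growth $(\Lambda,\kappa)$ and that $\tau\ge D$. Under every embedding $K\to\CC$ we have
\[
\log|\delta|\le N\tau\Bigl(2\log\Lambda-\frac1\kappa\log\frac\tau D\Bigr).
\]
\end{lem}

\begin{proof}
Take $R=(\tau/D)^{1/\kappa}\ge1$ and a corresponding function $\theta$. The functions $\theta^DF_j$ are holomorphic on the polydisc of radius $R/\Lambda$, and they are bounded there by $\Lambda^{DR^\kappa}=\Lambda^\tau$. Parseval's identity gives
\[
\sum_{\alpha}\bigl|[z^\alpha]\theta^DF_j\bigr|^2\,(R/\Lambda)^{2|\alpha|}\le\Lambda^{2\tau}.
\]
Since $\theta(0)=1$, formula \eqref{eq:triangular} shows that $\delta=\det([z^\alpha]\theta^DF_j)$. Multiply the row of index $\alpha$ by $(R/\Lambda)^{|\alpha|}$ and apply Hadamard's inequality to the columns. We obtain $|\delta|\,(R/\Lambda)^{N\tau}\le\Lambda^{N\tau}$, which is the claim.
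\end{proof}

\subsubsection{Comparing the Bounds}

\begin{prop}\label{prop:key}
If the chart has growth $(\Lambda,\kappa)$, then for all $D,T\ge1$
\[
\sum_{v\nmid q,\ p_v\le T}w_v\,\varepsilon_v\,\frac{\log p_v}{p_v}\ \ge\ \frac1\kappa\log\frac\tau D-4\log\Lambda-1 .
\]
\end{prop}

\begin{proof}
If $\tau<D$, the right-hand side is negative. Otherwise we insert Lemmas~\ref{lem:den} and~\ref{lem:norm} into the identity
\[
\frac{\log|\Norm_{K/\Q}\delta|}{[K:\Q]}=\sum_vw_v\,\ord_v(\delta)\log p_v
\]
and divide by $N\tau$. The places dividing $q$ contribute at most $2\log q\le2\log\Lambda$ to the denominator bound, and $\sum_p\frac{\log p}{p(p-1)}<1$.
\end{proof}

\section{Bounds on the Number of Primes}\label{sec:primes}

To apply Proposition~\ref{prop:key} we need $\tau$ to be much larger than $D$. For Theorem~\ref{thm:rank} we also need $\Delta$ to be full. Both are arranged with the following lemma.

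\begin{lem}\label{lem:diff}
Let $\alpha$ be the leading exponent of some $F\in\PP_D$, and let $\beta\in\N^d$ satisfy $\beta_j\le\alpha_j$ for all $j$. Then $\beta$ is the leading exponent of an element of $\PP_{mD}$.
\end{lem}

\begin{proof}
By the addition formula, $\Psi_0(f(z),f(z'))^D\,F(z+z')$ is a polynomial of degree at most $mD$ in the $f_i(z)$, with coefficients in $K\ps{z'}$. Apply $\partial_{z'}^{\alpha-\beta}$ and set $z'=0$. The result lies in $\PP_{mD}$. By Leibniz's rule it is the sum of
\[
\Psi_0(f(z),0)^D\,\partial^{\alpha-\beta}F(z)
\]
and of multiples of derivatives $\partial^\gamma F$ with $|\gamma|<|\alpha|-|\beta|$. The displayed term has leading exponent $\beta$, because $\Psi_0(0,0)=1$ and our order is invariant under translation. The other terms vanish to order greater than $|\beta|$.
\end{proof}

\subsection{The Proportion of Primes}

We use Philippon's zero estimate \cite[Thm.~2.1]{Phi86} in the case of a single point.

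\begin{thm}[Philippon]\label{thm:Phi}
Let $G$ be a connected commutative complex algebraic group of dimension $n$ with a fixed projective embedding, and let $\h\subset\Lie G$ be a subspace. There is a constant $c_0$ with the following property. Let $D,M\ge1$ be integers, and suppose that a form of degree $D$ does not vanish identically on $G$, but vanishes at $e$ to order at least $nM+1$ along $\h$. Then there is a connected algebraic subgroup $G'\ne G$ such that
\[
\binom{M+s}{s}\le c_0D^{\dim(G/G')},\qquad\text{where }s=\dim\bigl(\h/(\h\cap\Lie G')\bigr).
\]
\end{thm}

\begin{lem}\label{lem:interp}
Let $(G,\h)$ be semistable and let $n=\dim G$. There is a constant $c$ such that, for every $T\ge1$, the set $\Delta(D,T)$ is full for some $D\le cT^{d/n}$.
\end{lem}

\begin{proof}
The constants $c_1,c_2$ below depend only on the chart. In the conclusion of Theorem~\ref{thm:Phi}, semistability gives $s\ge1$ and $\dim(G/G')\le sn/d$. Hence $M^s\le s!\,c_0D^{sn/d}$. A polynomial of degree at most $D$ in the $x_i$ is the quotient of two forms of degree $O(D)$, the second of which does not vanish at $e$. It follows that such a polynomial either is zero on $G$, or gives a non-zero element of $\PP_D$ of order at most $c_1D^{d'}$, where $d'\coloneqq n/d$.

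Among the $x_i$ there are $n$ algebraically independent functions. So $\PP_D$ has at least $D^n/n!$ leading exponents, and they all lie in the cube $[0,c_1D^{d'}]^d$. The number of lattice points of this cube with some coordinate smaller than $T$ is at most
\[
dT\,(c_1D^{d'}+1)^{d-1}\le c_2TD^{n-d'}.
\]
Choose the smallest $D$ with $D^{d'}>n!\,c_2T$. Then some leading exponent of $\PP_D$ has all coordinates at least $T$. By Lemma~\ref{lem:diff}, the set $\Delta(mD,T)$ is full, and $mD=O(T^{d/n})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Choose a chart. By Lemma~\ref{lem:growth}\,(1) it has growth $(\Lambda,2)$ for some $\Lambda$. Let $T=\lfloor X\rfloor$ and take $D$ as in Lemma~\ref{lem:interp}. Then $\Delta$ is full, so $\varepsilon_v=\rho_v/d$ and $\tau=dT/(d+1)\ge T/2$. Proposition~\ref{prop:key} gives
\[
\sum_{v\nmid q,\ p_v\le X}w_v\,\frac{\rho_v}d\,\frac{\log p_v}{p_v}\ \ge\ \frac12\Bigl(1-\frac dn\Bigr)\log X-O(1).
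\]
It remains to multiply by $d$.
\end{proof}

This completes the proof of the inequalities in Theorems~\ref{thm:main} and~\ref{thm:ode}.

\subsection{An Explicit Bound}

The error term above depends on the semistable quotient and on the constants of Serre and Philippon. If we accept a smaller main term, none of these is needed.

\begin{thm}\label{thm:explicit}
Let $(G,\h)$ have a chart with parameters $(q,m,L)$, and suppose that $\h$ is not algebraic. Put $\Lambda\coloneqq\max(q,2dL)$ and $b\coloneqq d(d+1)\log_2(2m)$. Let $S$ be the set of places $v\nmid q$ at which $\h$ is not $p$-closed. Then for all $X\ge1$
\[
\mu_S(X)>\frac1b\log X-\log(44\,m\Lambda^4).
\]
In particular, $S$ contains a place above a prime $p\le(44\,m\Lambda^4)^b$.
\end{thm}

\begin{proof}
We may assume that $X^{1/(d(d+1))}\ge16m$, since the right-hand side is negative otherwise. Put
\[
D\coloneqq\lfloor X^{1/(d+1)}\rfloor-1,\qquad T\coloneqq\binom{D+d+1}{d+1}.
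\]
Then $D\ge\frac12X^{1/(d+1)}>2d+2$ and $T\le(D+1)^{d+1}\le X$.

The Zariski closure of $\exp(\h\otimes\CC)$ is an algebraic subgroup whose Lie algebra contains $\h$. As $\h$ is not algebraic, this subgroup has dimension at least $d+1$. So $d+1$ of the series $f_i$ are algebraically independent, and $\dim\PP_D\ge T$.

We claim that $\Delta=\Delta(mD,T)$ has at least $T$ elements. This is clear if all leading exponents of $\PP_D$ have total degree at most $T$. If one of them has larger degree, then by Lemma~\ref{lem:diff} the set $\Delta$ contains an exponent of each degree $0,1,\dots,T$.

Let $\tau$ be the mean of $|\alpha|$ over $\Delta$. At least half of the elements of $\Delta$ satisfy $|\alpha|\le2\tau$. Hence
\[
\prod_{i=1}^d\frac{2\tau+i}i\ \ge\ \frac T2\ \ge\ \frac D{2d+2}\prod_{i=1}^d\frac{D+i}i .
\]
This implies first that $2\tau>D$, and then that $(2\tau/D)^d\ge D/(2d+2)$. Since $(2d+2)^{1/d}\le4$, we get
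\[
\frac\tau{mD}\ge\frac{D^{1/d}}{8m}\ge\frac{X^{1/(d(d+1))}}{16m}.
\]
We apply Proposition~\ref{prop:key} to $\Delta(mD,T)$, with the growth from Lemma~\ref{lem:growth}\,(2). Since $\kappa\ge1$, and $\varepsilon_v\le\min(\rho_v,1)$ in all cases, we obtain
\[
\mu_S(X)\ge\frac1b\log X-\log(16m)-4\log\Lambda-1 .
\]
Finally, $1+\log16<\log44$.
\end{proof}

\section{An Effective Criterion for Abel's Problem}\label{sec:abel}

We call a polynomial $P(x,t)$ \emph{admissible} if it is absolutely irreducible, of total degree at most $n$ and of positive degree in $t$. To prove Theorem~\ref{thm:abel} we need charts whose parameters are polynomial in the height of $P$. We obtain them by specializing the generalized Jacobians of finitely many generic curves.

\begin{lem}\label{lem:family}
There is a constant $C_0=C_0(n)$ with the following property. Let $P\in\Z[x,t]$ be admissible, with coefficients bounded by $H$. Then there are a number field $K$ and an even integer $q\le(2H)^{C_0}$, with $K$ unramified outside $q$, such that the following objects exist over $\OO_K[1/q]$.
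\begin{enumerate}[(a)]
\itemsep0em
\item A smooth projective curve $\Gamma$ with geometrically connected fibres, and an open subscheme $\Gamma^\circ$ with non-empty fibres that is also open in $\{P=0,\ \partial_tP\ne0\}$. The polynomial $P$ is absolutely irreducible on every fibre.
\item Disjoint sections of $\Gamma$ outside of which $\omega=t\,dx$ is regular, and at which $\omega$ has residues in $\OO_K[1/q]$.
\item A smooth commutative group scheme $J$ with connected fibres, an invariant form $\tilde\omega$, and a morphism $\varphi\colon\Gamma^\circ\to J$ with $\varphi^*\tilde\omega=\omega$. On every fibre, $\varphi^*$ is injective on invariant forms.
\item A chart on $J\times\mathbb G_m$ for $\h=\ker(dy/y-\tilde\omega)$, with parameters $(q,m,L)$ such that $m\le C_0$, $1\le\dim\h\le C_0$ and $L\le(2H)^{C_0}$.
\end{enumerate}
\end{lem}

\begin{proof}
The admissible polynomials form a constructible subset of the affine space of coefficients over $\Q$. By Noetherian induction it suffices to prove the following. If $Z$ is an irreducible closed subvariety whose generic member is admissible, then the lemma holds, with some constant, for the integer points of a dense open subset of $Z$.

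Apply Theorem~\ref{thm:Ros} to the generic member. This gives the objects in (a)--(d) over a finite extension $F$ of $\Q(Z)$. They are described by finitely many equations, and their listed properties spread out from the generic fibre. So there is a polynomial $h$ with integer coefficients, not identically zero on $Z$, with the following property. Let $B_0\subset\Q(Z)$ be the ring generated by the coordinate functions. Then the objects exist, with the listed properties on every fibre, over a finite \'etale $B_0[1/h]$-algebra $B$ with fraction field $F$. In particular, the polynomials $P_{ij}$ and $\Psi_i$ of the chart have coefficients in $B$.

Let $P$ be an integer point of $Z$ with $h(P)\ne0$, and put $q_0=2|h(P)|$. The point $P$ defines a homomorphism $B_0[1/h]\to\Z[1/q_0]$. The base change of $B$ along it is finite \'etale over $\Z[1/q_0]$. Any of its connected components has the form $\OO_K[1/q_0]$, with $K$ unramified outside $q_0$. We specialize all objects along $B\to\OO_K[1/q_0]$.

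It remains to bound the parameters. The numbers $m$ and $\dim\h$ do not depend on $P$, and $q_0\le(2H)^{O(1)}$. There is an exponent $k\ge1$ such that $h^k\beta$ is integral over $B_0$ for each of the finitely many coefficients $\beta$ of the $P_{ij}$ and $\Psi_i$. Specializing a monic equation for $h^k\beta$, we see that its image is an algebraic integer whose conjugates are bounded by $(2H)^{O(1)}$. As $|h(P)|\ge1$, the same bound holds for the conjugates of the image of $\beta$. So we can take $q=q_0^k$ and $L=(2H)^{O(1)}$.
\end{proof}

We also need to know that an algebraic solution forces the $p$-curvature to vanish at \emph{every} prime not dividing $q$. This includes the primes that might divide the degree of the solution.

\begin{lem}\label{lem:converse}
In the situation of Lemma~\ref{lem:family}, suppose that \eqref{eq:abel} has a non-zero algebraic solution. Then its $p$-curvature vanishes for all $p\nmid q$.
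\end{lem}

\begin{proof}
Taking the norm of the solution, we find $k\ge1$ and a rational function $g$ on $\Gamma_\CC$ with $k\omega=dg/g$. We choose $k$ minimal. The divisor $\dv g=k\sum_a\res_a(\omega)\,[a]$ is defined over $K$, so after scaling we have $g\in K(\Gamma)$. Let $v$ lie above $p\nmid q$. Multiplying $g$ by a power of $p$, we may assume that it reduces to a non-zero function $\bar g$ on the fibre at $v$.

Suppose that $p\mid k$. Then $d\bar g=0$, so $\bar g$ is a $p$-th power. The residues of $\omega$ are rational and $v$-integral, so $\dv g=pE$ for a divisor $E$. The reduction of $E$ is the divisor of $\bar g^{1/p}$. Thus the class of $E$ is a $p$-torsion point of the Jacobian of $\Gamma$ that reduces to zero at $v$. Since $v$ is unramified and $p>2$, reduction is injective on $K$-rational torsion points \cite[Appendix]{Kat81}. Hence $E=\dv g_1$ for some function $g_1$, and $(k/p)\,\omega=dg_1/g_1$. This contradicts the minimality of $k$.

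So there is $k'$ with $kk'\equiv1\pmod p$. The function $\bar g^{k'}$ is a non-zero solution of the reduced equation, and therefore the $p$-curvature vanishes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:abel}]
Take the objects of Lemma~\ref{lem:family}, and let $\Lambda$ and $b$ be as in Theorem~\ref{thm:explicit}. We can choose $C$, depending only on $n$, such that
\[
C\ge2b\qquad\text{and}\qquad\sigma=(2H)^C\ge44\,m\Lambda^4 .
\]
In particular $\sigma\ge q$, so the $p$-curvature is defined for $p>\sigma$ by (a). By Lemma~\ref{lem:converse}, (1) implies (2), and clearly (2) implies (3).

Suppose that (1) fails, so that in particular $\omega\ne0$. We apply Lemma~\ref{lem:transfer} to $\varphi$ and to the identity map of $\mathbb G_m$, with the forms $\tilde\omega$ and $dy/y$. Its first part shows that $\h$ is not algebraic. Let $S$ be as in Theorem~\ref{thm:explicit}. That theorem gives
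\[
\mu_S(\sigma^C)>\frac Cb\log\sigma-\log\sigma\ge\log\sigma .
\]
On the other hand, $\mu_S(\sigma)\le\sum_{p\le\sigma}(\log p)/p<\log\sigma$ by \cite[(3.24)]{RS62}. So $S$ contains a place $v$ with $\sigma<p_v\le\sigma^C$. The reduction of $\tilde\omega$ at $v$ is non-zero, since $\h_v$ would otherwise be the Lie algebra of the fibre of $J$. By the second part of Lemma~\ref{lem:transfer}, the $p_v$-curvature of \eqref{eq:abel} is non-zero. Thus (3) fails.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Optimality of the Constants}

The first example is the familiar one of an elliptic curve with complex multiplication and a quadratic twist of it.

\begin{ex}\label{ex:lemniscate}
Let $E$ be the elliptic curve $t^2=1-x^4$, which has complex multiplication by $\Z[i]$, and let $\xi$ be the invariant derivation dual to $dx/t$. Let $\h\subset\Lie(E\times E)$ be the line spanned by $(\xi,\sqrt2\,\xi)$. It is not algebraic, because $\sqrt2\notin\Q(i)$. Modulo an odd prime $p$ we have $\xi^p=a_p\xi$, where the Hasse invariant $a_p$ vanishes exactly for $p\equiv3\pmod4$. Hence
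\[
(\xi,\sqrt2\,\xi)^p=a_p\Bigl(\xi,\Bigl(\frac2p\Bigr)\sqrt2\,\xi\Bigr).
\]
So $\h$ fails to be $p$-closed exactly for $p\equiv5\pmod8$, a set of density $1/4$. The corresponding separable equation is
\[
y'=\frac{\sqrt{2-2y^4}}{\sqrt{1-x^4}} .
\]
It has transcendental solutions, and its $p$-curvature vanishes for three quarters of all primes. Thus Theorem~\ref{thm:main} and Theorem~\ref{thm:ode}\,(1) are optimal.
\end{ex}

\begin{ex}\label{ex:CM}
Let $0<d<n$, and let $G$ be a geometrically simple abelian variety of dimension $n$ with complex multiplication by a field $F$ of degree $2n$. Take $K$ Galois over $\Q$ and sufficiently large. Then $\Lie G$ has a basis of eigenvectors $\xi_\iota$ for $F$, indexed by a set $I$ of $n$ embeddings $\iota\colon F\to K$. Let $\h$ be spanned by the $\xi_\iota$ with $\iota$ in a subset $I_0\subset I$ of size $d$. The pair $(G,\h)$ is semistable because $G$ is simple.

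Endomorphisms commute with $p$-th powers. So for almost all $v$, the derivation $\xi_\iota^p$ is a multiple of $\xi_{\mathrm{Frob}_v\circ\iota}$ if $\mathrm{Frob}_v\circ\iota\in I$, and it is zero otherwise. Hence
\[
\rho_v\le\#\{\iota\in I_0:\mathrm{Frob}_v\circ\iota\in I\setminus I_0\}.
\]
The Galois group acts transitively on the $2n$ embeddings of $F$. By Chebotarev's theorem, the right-hand side has mean value $d(n-d)/(2n)$. So the constant in Theorem~\ref{thm:rank} is attained for all $d$ and $n$.
\end{ex}

\subsection{Linear Equations}

The Liouvillian hypothesis cannot be removed from Theorem~\ref{thm:ode}\,(2).

\begin{ex}
Consider the Gauss hypergeometric equation with parameters $(\frac5{132},\frac{17}{132};\frac12)$. Its projective monodromy group is the infinite triangle group of type $(2,3,11)$. Let $p$ be a large prime and let $k$ be its inverse modulo $132$. By Katz's criterion \cite[\S6]{Kat72}, the $p$-curvature vanishes if and only if $\frac12$ lies between the fractional parts of $\frac{5k}{132}$ and $\frac{17k}{132}$. This means that $\sin\frac{10\pi k}{132}\,\sin\frac{34\pi k}{132}<0$, or equivalently that $\cos\frac{2\pi k}{11}<\cos\frac{\pi k}3=\frac12$. So the $p$-curvature vanishes exactly for $p\not\equiv\pm1\pmod{11}$, a set of density $4/5$.
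\end{ex}

Finally, the equation $y'=\sqrt2\,y/x$ has a transcendental solution, and its $p$-curvature vanishes for half of the primes. The optimal threshold for \emph{linear} equations with Liouvillian solutions therefore lies between $1/2$ and $3/4$. We have not determined it.

\begin{thebibliography}{ChCh85}
\itemsep0em

\bibitem[And04]{And04} Y.~Andr\'e, \emph{Sur la conjecture des $p$-courbures de Grothendieck--Katz et un probl\`eme de Dwork}, Geometric Aspects of Dwork Theory, de Gruyter, 2004, 55--112.

\bibitem[Bos01]{Bos01} J.-B.~Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES 93 (2001), 161--221.

\bibitem[BCR24]{BCR24} A.~Bostan, X.~Caruso and J.~Roques, \emph{Algebraic solutions of linear differential equations: an arithmetic approach}, Bull. Amer. Math. Soc. 61 (2024), 609--658.

\bibitem[Car58]{Car58} P.~Cartier, \emph{Questions de rationalit\'e des diviseurs en g\'eom\'etrie alg\'ebrique}, Bull. Soc. Math. France 86 (1958), 177--251.

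\bibitem[ChCh85]{ChCh85} D.~V.~Chudnovsky and G.~V.~Chudnovsky, \emph{Applications of Pad\'e approximations to the Grothendieck conjecture on linear differential equations}, Lecture Notes in Math. 1135, Springer, 1985, 52--100.

\bibitem[Fis05]{Fis05} S.~Fischler, \emph{Interpolation on algebraic groups}, Compos. Math. 141 (2005), 907--925.

\bibitem[FP25]{FP25} F.~F\"urnsinn and L.~Pannier, \emph{An effective version of Kronecker's theorem on the splitting of polynomials and the $p$-curvature conjecture for first-order differential equations}, arXiv preprint, 2025.

\bibitem[Gas10]{Gas10} C.~Gasbarri, \emph{Analytic subvarieties with many rational points}, Math. Ann. 346 (2010), 199--243.

\bibitem[Gra26]{Gra26} P.~Grabowski, \emph{On algebraic integrability of vector fields with rational function coefficients that separate variables}, arXiv:2609.00974.

\bibitem[Gra01]{Gra01} P.~Graftieaux, \emph{Formal groups and the isogeny theorem}, Duke Math. J. 106 (2001), 81--121.

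\bibitem[Her12]{Her12} M.~Herblot, \emph{Algebraic points on meromorphic curves}, arXiv:1204.6336.

\bibitem[Hon81]{Hon81} T.~Honda, \emph{Algebraic differential equations}, Symposia Mathematica XXIV, Academic Press, 1981, 169--204.

\bibitem[Kat72]{Kat72} N.~M.~Katz, \emph{Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration)}, Invent. Math. 18 (1972), 1--118.

\bibitem[Kat81]{Kat81} N.~M.~Katz, \emph{Galois properties of torsion points on abelian varieties}, Invent. Math. 62 (1981), 481--502.

\bibitem[Lau91]{Lau91} M.~Laurent, \emph{Sur quelques r\'esultats r\'ecents de transcendance}, Ast\'erisque 198--200 (1991), 209--230.

\bibitem[Mat26]{Mat26} T.~Matsusaka, \emph{One of the numbers $Z_{\mathcal A}(3)$ and $Z_{\mathcal A}(5)$ is non-zero}, arXiv:2611.36287.

\bibitem[Phi86]{Phi86} P.~Philippon, \emph{Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs}, Bull. Soc. Math. France 114 (1986), 355--383; errata, ibid. 115 (1987), 397--398.

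\bibitem[vdPS03]{vdPS03} M.~van der Put and M.~F.~Singer, \emph{Galois Theory of Linear Differential Equations}, Springer, 2003.

\bibitem[Ris70]{Ris70} R.~H.~Risch, \emph{The solution of the problem of integration in finite terms}, Bull. Amer. Math. Soc. 76 (1970), 605--608.

\bibitem[RS62]{RS62} J.~B.~Rosser and L.~Schoenfeld, \emph{Approximate formulas for some functions of prime numbers}, Illinois J. Math. 6 (1962), 64--94.

\bibitem[Ser79]{Ser79} J.-P.~Serre, \emph{Quelques propri\'et\'es des groupes alg\'ebriques commutatifs}, Appendix~II to M.~Waldschmidt, Nombres transcendants et groupes alg\'ebriques, Ast\'erisque 69--70 (1979).

\bibitem[Ser88]{Ser88} J.-P.~Serre, \emph{Algebraic Groups and Class Fields}, Springer, 1988.

\bibitem[Tan18]{Tan18} Y.~Tang, \emph{Cycles in the de Rham cohomology of abelian varieties over number fields}, Compos. Math. 154 (2018), 850--882.

\bibitem[W\"us89]{Wus89} G.~W\"ustholz, \emph{Algebraische Punkte auf analytischen Untergruppen algebraischer Gruppen}, Ann. of Math. 129 (1989), 501--517.

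\end{thebibliography}
\end{document}
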